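\documentclass[a4paper, 11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Stable blowup for wave maps into a negatively curved manifold in all supercritical dimensions}
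\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed six-dimensional manifold of negative sectional curvature for which the wave maps equation on $\RR^{1+d}$ has, in every dimension $d\geq3$, an open set of smooth data that blow up in finite time. No symmetry is imposed on the data, and the conclusion persists under all small perturbations of the target metric. Thus negative curvature, which guarantees global regularity for $d\leq2$, does not guarantee it even for generic data and generic metrics once $d\geq 3$. The blowup is governed by an asymptotically stable, discretely self-similar solution.
\end{abstract}

\maketitle

\section{Introduction}
Let $(N,g)$ be a Riemannian manifold. A smooth map $u$ from a region of Minkowski space $\RR^{1+d}$ to $N$ is a \emph{wave map} if, in local coordinates on $N$,
\begin{equation}
\label{WM}
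\Box u^{a}+\Gamma^{a}_{bc}(u)\,\pd^{\mu}u^{b}\pd_{\mu}u^{c}=0\,,\qquad \Box=-\pd_{t}^{2}+\Delta\,.
\end{equation}
Smooth Cauchy data have a unique local smooth solution, and the speed of propagation is one, see \cite{SS}. The conserved energy is critical for $d=2$ and supercritical for $d\geq3$.

In the supercritical range, singularities have mostly been studied for \emph{corotational} maps $u(t,x)=xf(t,|x|)$ into rotationally symmetric targets. M.~Ostermann \cite{Os1} characterized the Sobolev norms of radial functions and corotational maps on balls in terms of their profiles. This allows stability theorems for the reduced equation to be read as theorems about wave maps. The question behind that work is which singularities survive a perturbation of the data. For spheres much is known. The self-similar solution of \cite{Sh,TS,BB} is stable among corotational maps \cite{Do,CDX,Gl,DO}, also after a small rotationally symmetric deformation of the target \cite{DSW}. Its mode stability without symmetry was proved for $d=3$ by M.~Weissenbacher, H.~Koch and R.~Donninger \cite{WKD}, and its nonlinear stability without symmetry by R.~Donninger and F.~Moscatelli \cite{DM}.

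Negative curvature is regarded as defocusing. Indeed, for $d=2$, smooth finite energy wave maps into a closed negatively curved manifold stay smooth for all time, by a theorem of J.~Sterbenz and D.~Tataru \cite{ST}. In high dimensions there are counterexamples. Corotational blowup into suitable negatively curved targets was found by T.~Cazenave, J.~Shatah and A.~S.~Tahvildar-Zadeh \cite{CST} for $d=7$, by R.~Donninger and I.~Glogi\'c \cite{DG} for $d\geq8$, and recently by X.~Wei \cite{Wei} for $d=6$. In \cite{DG} the solution for $d=9$ is also shown to be stable among corotational maps. These results concern symmetric data and symmetric targets, and they leave open whether such singularities are exceptional. To our knowledge, an open set of blowup data without symmetry has not been obtained for a negatively curved target in any dimension.

In this paper, we show that one negatively curved target has stable blowup in every supercritical dimension, including the physical dimension $d=3$. The stability holds with respect to both the data and the metric.

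\subsection{Stable blowup}
We pose data $\mathbf{u}=(u,\pd_{t}u)$ at time $t=-1$. Sobolev distances are measured after fixing an embedding of $N$ in a Euclidean space.

\begin{theorem}
\label{THMblowup}
There is a closed six-dimensional Riemannian manifold $(N,g)$ of negative sectional curvature with the following property. For every $d\geq3$ there are an integer $k$, a number $\delta_{*}>0$ and smooth data $\mathbf{u}_{*}$ on $\RR^{d}$, constant outside a compact set, such that for all smooth metrics $\tilde g$ on $N$ and all smooth data $\mathbf{u}$ with
\begin{equation*}
\|\tilde g-g\|_{C^{k+1}(N)}\leq\delta_{*}\,,\qquad
\|\mathbf{u}-\mathbf{u}_{*}\|_{H^{k}(\BB^{d}_{2})\times H^{k-1}(\BB^{d}_{2})}\leq\delta_{*}\,,
\end{equation*}
the wave map $u$ into $(N,\tilde g)$ with data $\mathbf{u}$ blows up in finite time. More precisely, there is a point $(t_{*},x_{*})$ with $|t_{*}|<\frac12$ such that $u$ exists and is smooth in the cone
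\begin{equation*}
\{(t,x)\mid -1\leq t<t_{*},\ |x-x_{*}|\leq t_{*}-t\}\,,
\end{equation*}
and $|\pd u|$ is unbounded near its tip.
\end{theorem}

By \cite{ST}, the range $d\geq3$ is optimal. Passing to the universal cover gives the same statement for a complete, simply connected, negatively curved target.

\subsection{The blowup profile}
Put $s=-t$ and $x'=(x_{1},x_{2},x_{3})$. There are a chart of $N$ with values in $\RR^{3}\times\CC\times\RR$, a frequency $\omega>0$ and a smooth nowhere vanishing function $v$ such that
\begin{equation}
\label{Profile}
u_{*}(t,x)=\Big(\frac{x'}{s}\,,\ s^{-i\omega}\,v\Big(\frac{|x'|}{s}\Big)\,,\ 0\Big)
\end{equation}
is a wave map into $(N,g)$. It is invariant under the dilation by $e^{-2\pi/\omega}$, and $\mathbf{u}_{*}$ agrees with its Cauchy data near the closed unit ball. Let $\mathfrak{A}_{d}$ be the group generated by the Poincar\'e transformations and the dilations of $\RR^{1+d}$.

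\begin{theorem}
\label{THMprofile}
In the setting of Theorem \ref{THMblowup}, let $\tilde g=g$ and denote the distance from $\mathbf{u}$ to $\mathbf{u}_{*}$ by $\delta$. There is $\Lambda\in\mathfrak{A}_{d}$, at distance $O(\delta)$ from the identity, such that $\Lambda(0)=(t_{*},x_{*})$ and
\begin{equation*}
|u\circ\Lambda-u_{*}|+s\,|\pd(u\circ\Lambda-u_{*})|\lesssim\delta\,s^{\gamma}
\end{equation*}
for $|x|\leq s\leq\frac12$, $s>0$. The exponent $\gamma>0$ and the implicit constant do not depend on $\mathbf{u}$.
\end{theorem}

\begin{remark}
The curvature of our target is not close to constant, and we do not decide whether stable blowup occurs for hyperbolic space. We describe the solution only in a backward light cone, so $t_{*}$ need not be its first singular time.
\end{remark}

\subsection{Strategy}
The starting point is the self-similar map into $S^{3}$. It cannot be placed in a negatively curved manifold, since its trace on the light cone is a harmonic two-sphere. In Section \ref{SecSpiral} we couple it to a self-excited complex oscillator. This produces a spectrally stable wave map into a five-dimensional manifold which is an \emph{immersion} of spacetime. Because the Minkowski metric is indefinite, the target then carries a positive definite tensor whose pullback is trace-free. In Section \ref{SecTarget} we realize this target as a convex hypersurface in a negatively curved manifold, with a multiple of that tensor as second fundamental form. The solution remains a wave map. Making the normal curvature very negative gives the normal perturbations a large mass, and spectral stability survives. Section \ref{SecProof} contains the nonlinear argument.

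The only result on blowup that we use is the theorem of \cite{WKD}, stated in Section \ref{SecCore}. Several ideas come from elsewhere. T.~Tao \cite{Ta} designed defocusing potentials around a prescribed embedded solution. Self-similarity up to a rotation is familiar from gravitational collapse \cite{HE}. The large mass acts like the strong constraining force of \cite{RU}, and we pass to a closed manifold as in \cite{FJ}. The semigroup framework in similarity coordinates goes back to \cite{Do}, see \cite{Os2} for the nonradial setting and \cite{MRRS} for the use of high regularity to gain dissipation.

\subsection{Notation}
The open ball of radius $R$ in $\RR^{d}$ is $\BB^{d}_{R}$. We use the similarity coordinates $\tau=-\log s$, $\xi=x/s$, and write $\varrho=|\xi|$, $\theta=\xi/|\xi|$ and $\cC_{R}=\{s>0,\ |x|\leq Rs\}$. For a symmetric two-tensor $b$ on the target we put $b[u]=b(\pd^{\mu}u,\pd_{\mu}u)$. The norm of $\cH^{k}=H^{k}(\BB^{d}_{R})\times H^{k-1}(\BB^{d}_{R})$ is $\|\,.\,\|_{k}$. Spectra refer to complexifications.

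\section{Linearization in similarity coordinates}
Let $g$ be a metric on an open subset of $\RR^{n}$, and let $J$ be a skew-symmetric matrix such that $e^{\tau J}$ acts by isometries. We call a wave map on $\cC_{R}$, $R\geq1$, a \emph{spiral} if it has the form $u=e^{\tau J}U(\xi)$ with $U\in C^{\infty}(\overline{\BB^{d}_{R}})$. A \emph{Jacobi field} $\phi$ is a solution of the linearization of \eqref{WM} at $u$. In the variables $f_{1}=e^{-\tau J}\phi$, $f_{2}=se^{-\tau J}\pd_{t}\phi$ the linearized equation reads $\pd_{\tau}\bff=\bL\bff$, where
\begin{equation}
\label{Generator}
\bL\bff=\begin{bmatrix} f_{2}-\xi\cdot\nabla f_{1}-Jf_{1}\\ \Delta f_{1}-\xi\cdot\nabla f_{2}-f_{2}+P^{j}\pd_{j}f_{1}+P^{0}f_{2}+Qf_{1}\end{bmatrix}
\end{equation}
with smooth matrix-valued functions $P^{j},P^{0},Q$ of $\xi$. The boundary of $\cC_{R}$ is null or spacelike. Hence the theory of linear wave equations shows that any operator of the form \eqref{Generator} generates a strongly continuous semigroup $\bS(\tau)$ on each $\cH^{k}$, $k\geq1$. The terms with $J,P^{j},P^{0},Q$ are bounded on $\cH^{k}$.

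\subsection{Quasi-compactness}
We need estimates that are uniform in a mass $M\geq0$. If $M>0$, assume that the last row and column of $J$ vanish, and denote the last components of $f_{1},f_{2}$ by $\nu_{1},\nu_{2}$. Let $\bL_{M}$ be obtained by adding $-M^{2}\nu_{1}$ to the equation for $\nu_{2}$, and put
\begin{equation*}
\|\bff\|_{k,M}^{2}=\|\bff\|_{k}^{2}+M^{2}\|\nu_{1}\|_{H^{k-1}}^{2}\,.
\end{equation*}

\begin{lemma}
\label{Energy}
There is $k_{0}$ such that for all $j\geq1$ and $k\geq k_{0}$ the semigroup of $\bL_{M}$ satisfies
\begin{align}
\|\bS_{M}(\tau)\bff\|_{j,M}&\leq C_{j}e^{C_{j}\tau}\|\bff\|_{j,M}\,,\label{Growth}\\
\|\bS_{M}(\tau)\bff\|_{k,M}&\leq C_{k}e^{-\tau}\|\bff\|_{k,M}+C_{k}e^{C_{k}\tau}\|\bff\|_{1,M}\,.\label{LY}
\end{align}
The number $k_{0}$ and the constants are independent of $M$ and locally uniform in the coefficients.
\end{lemma}
\begin{proof}
For a smooth solution let $E_{j}$ be the sum of the integrals
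\begin{equation*}
\int_{\BB^{d}_{R}}|\nabla\pd^{I}f_{1}|^{2}+|\pd^{I}f_{2}|^{2}+M^{2}|\pd^{I}\nu_{1}|^{2}
\end{equation*}
over all $I\in\{1,\ldots,d\}^{j-1}$. Commuting $\pd^{I}$ with $-\xi\cdot\nabla$ produces the term $-(j-1)\pd^{I}\bff$. When we differentiate $E_{j}$ and integrate by parts, the boundary term is nonpositive because $R\geq1$, and the two terms $\pm2M^{2}\Re\langle\pd^{I}\nu_{1},\pd^{I}\nu_{2}\rangle$ cancel. Therefore
\begin{equation*}
E_{j}'\leq(C_{0}-2j)E_{j}+C_{j}\|\bff\|_{j-1,M}^{2}\,,
\end{equation*}
where $C_{0}$ is independent of $j$ and $M$, and $\|\bff\|_{0,M}:=\|f_{1}\|_{L^{2}}$. Together with $\pd_{\tau}\|f_{1}\|_{L^{2}}^{2}\lesssim\|\bff\|_{1}^{2}$ this gives \eqref{Growth}. Interpolation gives $\|\bff\|^{2}_{k-1,M}\leq\varepsilon E_{k}+C_{\varepsilon}\|\bff\|_{1,M}^{2}$ uniformly in $M$. So $E_{k}'\leq-2E_{k}+C\|\bff\|_{1,M}^{2}$ if $2k\geq C_{0}+3$, and \eqref{LY} follows.
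\end{proof}

From now on $k$ is a large integer with $k\geq k_{0}$ and $k>\frac d2+2$. The embedding $\cH^{k}\subset\cH^{1}$ is compact. By \eqref{LY} and Hennion's theorem \cite{He}, the essential spectral radius of $\bS(\tau)$ is at most $e^{-\tau}$. This has the following consequences, see \cite[Sections IV.2 and V.3]{EN}.

For $c>-1$, the spectrum of $\bL$ in $\{\Re\lambda\geq c\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{c'\tau})$ for some $c'<c$ on the complementary invariant subspace. The resolvents for different $k$ agree on the smaller space, which is dense in the larger one. So the finite-dimensional generalized eigenspaces $\cV_{\lambda}$ do not depend on $k$, and they consist of functions in $C^{\infty}(\overline{\BB^{d}_{R}})$. The solutions with data in $\cV_{\lambda}$ are called \emph{modes} with exponent $\lambda$.

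If the coefficients depend smoothly on parameters, then $\bS(1)$ is norm continuous in them. So, as long as the line $\Re\lambda=c$ contains no eigenvalue, the spectral projection for $\{\Re\lambda>c\}$ has locally constant rank and depends smoothly on the parameters. In particular the \emph{index}
\begin{equation*}
\ind\bL=\sum_{\Re\lambda\geq0}\dim\cV_{\lambda}\,,\qquad\text{computed for }R=1\,,
\end{equation*}
is upper semicontinuous.

\subsection{Symmetry modes}
Let $\mathfrak{a}_{d}$ be the Lie algebra of $\mathfrak{A}_{d}$, viewed as a space of affine vector fields. For $Z\in\mathfrak{a}_{d}$, the derivative $Zu$ is a Jacobi field. It gives an element of $\ker(\bL-1)$ if $Z$ is constant and of $\ker\bL$ if $Z$ is linear. We call $u$ \emph{spectrally stable} on $\cC_{R}$ if these fields span $\bigoplus_{\Re\lambda\geq0}\cV_{\lambda}$. If $d=3$ and $u$ is an immersion, they span a space of dimension $4+7=11$.

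\begin{lemma}
\label{Lift}
Let $u$ be an immersed spiral on $\cC_{R}\subset\RR^{1+3}$ with $\ind\bL\leq11$. Then for every $d\geq3$ the map $(t,x)\mapsto u(t,x')$ is spectrally stable on $\cC_{R}\subset\RR^{1+d}$.
\end{lemma}
\begin{proof}
Let $d=3$. Restriction from $\BB^{3}_{R}$ to $\BB^{3}_{1}$ is injective on each $\cV_{\lambda}$. Otherwise its kernel contains an eigenvector $\bff\neq0$, which vanishes to infinite order at $\varrho=1$. By finite speed of propagation and the energy estimate,
\begin{equation*}
e^{\tau\Re\lambda}\|\bff\|_{1}\leq Ce^{C\tau}\|\bff\|_{(H^{1}\times L^{2})(\BB^{3}_{R(\tau)})}\,,\qquad R(\tau)=1+(R-1)e^{-\tau}\,.
\end{equation*}
The right-hand side decays faster than any exponential, a contradiction. This settles $d=3$.

Let $d>3$. For $j>3$ the coefficients do not depend on $\xi_{j}$, so $\pd_{j}\bL=(\bL-1)\pd_{j}$ and $\pd_{j}$ maps $\cV_{\lambda}$ to $\cV_{\lambda+1}$. The common kernel of these maps is the generalized eigenspace $\cV^{(3)}_{\lambda}$ of the three-dimensional problem. Thus
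\begin{equation*}
\dim\cV_{\lambda}\leq\dim\cV^{(3)}_{\lambda}+(d-3)\dim\cV_{\lambda+1}\,.
\end{equation*}
Since $\cV_{\lambda}=0$ for large $\Re\lambda$, we get $\dim\cV_{1}\leq4$, $\dim\cV_{0}\leq7+4(d-3)$, and $\cV_{\lambda}=0$ for all other $\lambda$ with $\Re\lambda\geq0$. The Lorentz generators that mix $x_{j}$, $j>3$, with $(t,x')$ give the $4(d-3)$ additional modes $x_{j}\pd_{\mu}u$, $0\leq\mu\leq3$. So the symmetry modes attain these bounds.
\end{proof}

\section{A spectrally stable immersed spiral}
\label{SecSpiral}
In this section and the next, $d=3$ and spectra are computed for $R=1$.

\subsection{The corotational core}
\label{SecCore}
Let $u=U(\xi)$ be a self-similar wave map, so $J=0$, and let $D$ be the pulled back connection. The Jacobi equation is $\mathcal{P}(\pd_{\tau})\phi=0$, where
\begin{equation}
\label{Pencil}
\mathcal{P}(\lambda)=D_{i}(\delta^{ij}-\xi^{i}\xi^{j})D_{j}-2(\lambda-1)\xi^{i}D_{i}-\lambda(\lambda+1)+\mathcal{R}
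\end{equation}
and $\mathcal{R}\phi=(\delta^{ij}-\xi^{i}\xi^{j})\operatorname{Rm}(\phi,\pd_{i}U)\pd_{j}U$ is symmetric. At $\varrho=1$ the second radial derivatives drop out, and the equation becomes
\begin{equation}
\label{Cone}
\pd_{\tau}\ell(\phi)=\mathcal{J}\big(\phi|_{S^{2}}\big)\,,\qquad \ell(\phi):=(\pd_{\tau}\phi+\phi+2D_{\varrho}\phi)|_{S^{2}}\,.
\end{equation}
Here $\mathcal{J}$ is the Jacobi operator of the map $U|_{S^{2}}$. We also regard $\ell$ as a linear function of the data $\bff$.

On a neighbourhood of the closed unit ball in $\RR^{3}\ni p$, with polar coordinates again denoted by $(\varrho,\theta)$, consider for small $\alpha$ the metric
\begin{equation*}
b_{\alpha}=A\dd\varrho^{2}+B\dd\theta^{2}\,,\qquad A=4(1+\varrho^{2})^{-2-\alpha}\,,\qquad B'=(1-\varrho^{2})\big(\tfrac12\varrho^{2}A'+2\varrho A\big)\,,\quad B(0)=0\,.
\end{equation*}
The functions $A,B$ are even and $B=\varrho^{2}A+O(\varrho^{4})$. So $b_{\alpha}$ is smooth at $p=0$ by Whitney's lemma, see \cite[Lemma 1.1]{Os1}. The equation for $B$ is exactly the wave maps equation for the corotational map $p=\xi$. For $\alpha=0$ we get the round metric $4(1+\varrho^{2})^{-2}|\mathrm{d}p|^{2}$, and $p=\xi$ is the self-similar solution into $S^{3}$ in stereographic coordinates. We use the following result.

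\begin{theorem}[Weissenbacher, Koch, Donninger \cite{WKD}]
\label{THMwkd}
Let $\alpha=0$. Every Jacobi field $e^{\lambda\tau}W(\xi)$ along $p=\xi$ with $0\neq W\in C^{\infty}(\overline{\BB^{3}_{1}})$ and $\Re\lambda\geq0$ comes from a symmetry. That is, either $\lambda=1$ and it lies in the four-dimensional space generated by spacetime translations, or $\lambda=0$ and it lies in the nine-dimensional space generated by Lorentz boosts and by the isometries of $S^{3}$.
\end{theorem}

Three of the isometries tilt the equator. They do not correspond to symmetries of spacetime, and the parameter $\alpha$ serves to damp them.

\begin{lemma}
\label{Core}
For small $\alpha>0$, the wave map $p=\xi$ into $b_{\alpha}$ has index at most $10$.
\end{lemma}
\begin{proof}
Let $\alpha=0$. A Jordan chain at $\lambda=1$ gives $\mathcal{P}(1)W_{2}=(2\xi^{i}D_{i}+3)W_{1}$ with a nonzero real translation mode $W_{1}=c_{0}\xi+c$. The operator $\mathcal{P}(1)$ is symmetric on smooth sections over the closed ball. Pairing with $W_{1}$ gives $\int_{S^{2}}|W_{1}|^{2}=0$, which is false. So $\dim\cV_{1}=4$.

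For $e\in\RR^{3}$ define vector fields along $S^{2}$ by
\begin{equation*}
K^{1}_{e}=(e\cdot\theta)\theta\,,\qquad K^{2}_{e}=e-(e\cdot\theta)\theta\,,\qquad K^{3}_{e}=e\times\theta\,.
\end{equation*}
Let $\mathcal{K}$ be their nine-dimensional span. Let $\Pi$ and $\Pi_{1}$ be the orthogonal projections in $L^{2}(S^{2})$ onto $\mathcal{K}$ and onto the span of the $K^{1}_{e}$. For every $\alpha$ we have $B'(1)=0$, so the sphere $\varrho=1$ is totally geodesic. On tangential fields, $\mathcal{J}$ is the Jacobi operator of the identity map of $S^{2}$, which annihilates the conformal fields $K^{2}_{e},K^{3}_{e}$. On normal fields it is $\Delta_{S^{2}}-B''(1)/A(1)=\Delta_{S^{2}}+2-\alpha$. Thus \eqref{Cone} gives
\begin{equation}
\label{ConeProjected}
\Pi\ell(\bL\bff)=-\alpha\,\Pi_{1}(f_{1}|_{S^{2}})\,.
\end{equation}
For $\alpha=0$, the orthonormal frame $\frac12(1+\varrho^{2})\pd_{p_{i}}$ is parallel along rays. In this frame the kernel of $\bL$ is spanned by the tilts, boosts and rotations
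\begin{equation*}
W^{1}_{e}=K^{1}_{e}+\frac{1-\varrho^{2}}{1+\varrho^{2}}K^{2}_{e}\,,\qquad
W^{2}_{e}=\frac{2\big((1-\varrho^{2})K^{1}_{e}+K^{2}_{e}\big)}{1+\varrho^{2}}\,,\qquad
W^{3}_{e}=\frac{2\varrho}{1+\varrho^{2}}K^{3}_{e}\,.
\end{equation*}
We compute
\begin{equation*}
\ell(W^{1}_{e})=K^{1}_{e}-2K^{2}_{e}\,,\qquad\ell(W^{2}_{e})=-4K^{1}_{e}-K^{2}_{e}\,,\qquad\ell(W^{3}_{e})=K^{3}_{e}\,.
\end{equation*}
So $\Pi\ell$ is an isomorphism from $\ker\bL$ to $\mathcal{K}$. By \eqref{ConeProjected} it vanishes on the range of $\bL$. Hence there are no Jordan chains at $0$, and the index for $\alpha=0$ is $13$.

For small $\alpha$, the map $\Pi\ell$ remains an isomorphism on the nine-dimensional spectral subspace for the eigenvalues near $0$. By \eqref{ConeProjected}, $\bL$ acts there as $-\alpha G_{\alpha}$, where $G_{\alpha}\bff=(\Pi\ell)^{-1}\Pi_{1}(f_{1}|_{S^{2}})$. The operator $G_{0}$ annihilates $W^{2}_{e},W^{3}_{e}$ and maps $W^{1}_{e}$ to $\frac19(W^{1}_{e}-2W^{2}_{e})$. So three eigenvalues of $\bL$ equal $-\alpha/9+o(\alpha)$.
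\end{proof}

\subsection{An oscillator}
For a real radial function $V$, let $\bL_{V}$ be the generator of the scalar equation
\begin{equation}
\label{Scalar}
\Box w=s^{-2}V(\xi)\,w\,.
\end{equation}

\begin{lemma}
\label{Oscillator}
There are smooth real radial functions $V,\chi$ on $\RR^{3}$ and numbers $\omega>0$, $R'>1$ with the following properties.
\begin{enumerate}
\item The spectrum of $\bL_{V}$ in $\{\Re\lambda\geq0\}$ consists of the algebraically simple eigenvalues $\pm i\omega$.
\item The mode with exponent $i\omega$ has the form $e^{i\omega\tau}v(\varrho)$. It extends to a smooth, nowhere vanishing solution of \eqref{Scalar} on a neighbourhood of $\cC_{R'}$.
\item The eigenvalue $\lambda(\beta)$ of $\bL_{V+\beta\chi}$ with $\lambda(0)=i\omega$ satisfies $\Re\lambda'(0)<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth radial function $\zeta\geq0$ with $\{\zeta>0\}=\BB^{3}_{1/2}$ and $\int\zeta=1$, and put
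\begin{equation*}
\psi=1+|\,.\,|^{-1}*\zeta\,,\qquad\chi=4\pi(1-\varrho^{2})\zeta/\psi\,,\qquad V=\mu-\kappa\chi\,.
\end{equation*}
The parameters $(\kappa,\mu)$ will be close to $(1,0)$. Since $s^{2}\Box\psi=(1-\varrho^{2})\Delta_{\xi}\psi$, the function $\psi(\xi)$ solves \eqref{Scalar} for $(\kappa,\mu)=(1,0)$. Let $\bar\ell(w)$ be the mean of $\ell(w)$ over $S^{2}$, with $D=\nabla$. If $\bar w$ is the spherical mean of $w$ and $r=|x|$, then $\bar\ell(w)=(\pd_{r}-\pd_{s})(r\bar w)|_{r=s}$. In particular $\bar\ell(1)=1$. Also $\bar\ell(\psi)=0$, because $\psi=(r+s)/r$ for $\varrho\geq\frac12$. The scalar version of \eqref{Cone} is
\begin{equation}
\label{ConeScalar}
\pd_{\tau}\bar\ell(w)=-\mu\,\bar w|_{\varrho=1}\,.
\end{equation}

\emph{Step 1: an integral equation for $\mu=0$.} Consider the retarded potential
\begin{equation*}
(\mathcal{T}w)(s,x)=\int_{\RR^{3}}\frac{(s^{-2}\chi w)(s+|x-\tilde x|,\tilde x)}{4\pi|x-\tilde x|}\dd\tilde x\,.
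\end{equation*}
The integral extends over a bounded part of the open convex cone $\Omega=\{|x|<s/2\}$. The operator $\mathcal{T}$ preserves smoothness, commutes with dilations and satisfies $\Box\mathcal{T}w=-s^{-2}\chi w$. Outside $\Omega$, the spherical mean of $\mathcal{T}w$ is an outgoing wave $F(s+r)/r$, so $\bar\ell(\mathcal{T}w)=0$.

A mode of the free wave equation with $\Re\lambda>-1$ is constant. Indeed, its spacetime derivatives of high order are modes whose exponent exceeds the growth bound. They vanish, so the mode is a polynomial, homogeneous of degree $-\lambda$. Consequently, for $\mu=0$, every mode $w$ with $\Re\lambda>-1$ satisfies $w=\kappa\mathcal{T}w+\bar\ell(w)$, and $\bar\ell(w)=0$ unless $\lambda=0$. In particular $\psi=\mathcal{T}\psi$. For $\vartheta=w/\psi$ and $z\in\cC_{1}$ the equation therefore takes the form
\begin{equation}
\label{Markov}
\vartheta(z)=\kappa\int\vartheta\dd\pi_{z}+\frac{\bar\ell(w)}{\psi(z)}\,,
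\end{equation}
where $\pi_{z}$ is a \emph{probability} measure. It has a positive density on the intersection of $\Omega$ with the backward null cone of $z$. On its support, $0\leq\tau(z)-\tau\leq C$ uniformly in $z$, and $\int(\tau(z)-\tau)\dd\pi_{z}>0$.

\emph{Step 2: the spectrum for $(\kappa,\mu)=(1,0)$.} Let $\vartheta=e^{\lambda\tau}\Theta(\xi)\neq0$ solve \eqref{Markov} with $\Re\lambda\geq0$ and $\bar\ell(w)=0$. Take $z$ where $|\Theta|$ is maximal. Then \eqref{Markov} forces $\Re\lambda=0$ and $\vartheta=\vartheta(z)$ on the support of $\pi_{z}$. We can repeat the argument at each point of this support. Timelike separated points of $\Omega$ can be joined within $\Omega$ by a broken null line. So $\vartheta$ is constant on the part of $\Omega$ in the chronological past of some point of $\Omega$. It follows that $\lambda=0$ and that $\Theta$ is constant on $\BB^{3}_{1/2}$, hence everywhere by \eqref{Markov}.

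If $\vartheta=\Theta(\xi)$ is a real solution, evaluating \eqref{Markov} at the maximum and at the minimum of $\Theta$ shows that $\bar\ell(w)=0$. So $0$ is the only eigenvalue with $\Re\lambda\geq0$, and $\ker\bL_{V}$ is spanned by the data $\be_{0}$ of $\psi$. If $\vartheta=\tau+\Theta(\xi)$ is a real solution, evaluating \eqref{Markov} at the maximum of $\Theta$ shows that $\bar\ell(w)>0$. By \eqref{ConeScalar}, $\bar\ell$ vanishes on the range of $\bL_{V}$, so Jordan chains have length at most two. It also vanishes on the invariant complement of $\cV_{0}$. As $\bar\ell\neq0$ and $\bar\ell(\be_{0})=0$, the space $\cV_{0}$ is larger than the kernel. Therefore $\cV_{0}$ has a real basis $\be_{0},\be_{1}$ with
\begin{equation*}
\bL_{V}\be_{1}=\be_{0}\,,\qquad\bar\ell(\be_{1})>0\,.
\end{equation*}

\emph{Step 3: unfolding.} For $(\kappa,\mu)$ near $(1,0)$, the operator $\bL_{V}$ has two eigenvalues near $0$, and the rest of its spectrum lies in $\{\Re\lambda<0\}$. Continue $\be_{0},\be_{1}$ smoothly to a real basis of the corresponding spectral subspace, keeping $\bar\ell(\be_{0})=0$. Let $L$ be the matrix of $\bL_{V}$ in this basis. Applying \eqref{ConeScalar} to the basis vectors gives
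\begin{equation*}
L=\begin{pmatrix}o(1)&1+o(1)\\-\mu(c+o(1))&O(\mu)\end{pmatrix}\,,\qquad c>0\,,
\end{equation*}
as $(\kappa,\mu)\to(1,0)$. Hence $\det L>0$ for small $\mu>0$.

For $\mu=0$, the vector $\be_{0}$ is an eigenvector with eigenvalue $\lambda=\tr L=O(\kappa-1)$. The corresponding function $\Theta$ is close to $1$. At its minimum, \eqref{Markov} gives
\begin{equation*}
1\geq\kappa\int e^{\lambda(\tau-\tau(z))}\dd\pi_{z}\geq\kappa\big(1-C\max\{\lambda,0\}\big)\,.
\end{equation*}
For $\kappa>1$ this implies $\lambda\gtrsim\kappa-1$. So $\pd_{\kappa}\tr L>0$ near $(1,0)$. By the implicit function theorem, for small $\mu>0$ we can choose $\kappa$ near $1$ with $\tr L=0$. The eigenvalues of $L$ are then $\pm i\omega$ with $\omega>0$, and $2\Re\lambda'(0)=-\pd_{\kappa}\tr L<0$. This proves (1) and (3).

The eigenfunction $v$ for $i\omega$ is radial, because the eigenvalue is simple. After normalization it tends to $\psi$ as $\mu\to0$, so it has no zeros for small $\mu$. Near $\varrho=1$ it solves an analytic ordinary differential equation with a regular singular point whose exponents are $0$ and $1-i\omega$. Being smooth, $v$ is a multiple of the analytic Frobenius solution. Thus it extends beyond $\varrho=1$, which proves (2).
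\end{proof}

\subsection{Coupling}
Fix $\alpha$ as in Lemma \ref{Core} and $V,\chi,v,\omega$ as in Lemma \ref{Oscillator}. Decrease $R'>1$ so that $R'<\sqrt3$ and $b_{\alpha}$ is a metric near $\overline{\BB^{3}_{R'}}$. Let $e^{\tau J}(p,w)=(p,e^{i\omega\tau}w)$ on $\RR^{3}\times\CC$, and define
\begin{equation*}
u_{0}=\big(\xi,\ e^{i\omega\tau}v(\varrho)\big)\,.
\end{equation*}
This map is an immersion of $\cC_{R'}$. Its image is the compact set $\mathcal{Q}=\{|p|\leq R',\ |w|=|v(|p|)|\}$.

\begin{lemma}
\label{Coupling}
On a neighbourhood of $\mathcal{Q}$ there are Riemannian metrics $h,a,m$, invariant under $e^{\tau J}$, such that $u_{0}$ is a spiral for $h$ with index $11$, and
\begin{equation}
\label{Traces}
a[u_{0}]=0\,,\qquad m[u_{0}]=s^{-2}\,.
\end{equation}
\end{lemma}
\begin{proof}
Regard $V,\chi,v$ as functions of $\varrho=|p|$. For $\beta>0$ put
\begin{equation*}
\Psi=V\big(|w|^{2}-|v|^{2}\big)+\frac{\beta\chi}{2|v|^{2}}\big(|w|^{2}-|v|^{2}\big)^{2}\,,\qquad
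\tilde B'=\tfrac12\varrho^{2}V\,(|v|^{2})'\,,\quad\tilde B(0)=0\,,
\end{equation*}
and for small $\varepsilon>0$ let
\begin{equation*}
h=b_{\alpha}+\varepsilon\Big(|\mathrm{d}w|^{2}+\Psi\,b+\tilde B\dd\theta^{2}\Big)\,,\qquad b=\frac{|\mathrm{d}p|^{2}}{3-|p|^{2}}\,.
\end{equation*}
The function $\tilde B$ is even and $O(\varrho^{4})$, so $h$ is a smooth metric near $\mathcal{Q}$. The wave maps equation for $w$ is
\begin{equation}
\label{wEquation}
\Box w=\Big(V+\beta\chi\,\frac{|w|^{2}-|v|^{2}}{|v|^{2}}\Big)\,b[p]\,w\,.
\end{equation}
Since $b[\xi]=s^{-2}$, it holds for $u_{0}$. Next consider a variation $\delta p$ of the action at $u_{0}$, with radial part $\delta\varrho$. The contribution of $b_{\alpha}$ vanishes. Since $\Psi=0$ along $u_{0}$ and $x\mapsto x/|x|$ is harmonic, the remaining terms contribute
\begin{equation*}
\varepsilon\int s^{-2}\big(2\varrho^{-2}\tilde B'-V(|v|^{2})'\big)\,\delta\varrho=0\,.
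\end{equation*}
So $u_{0}$ is a wave map.

As $\varepsilon\to0$, the equation for $p$ converges smoothly to the wave maps equation for $b_{\alpha}$, while \eqref{wEquation} does not depend on $\varepsilon$. So the generator converges to a block triangular operator. Its first diagonal block has index at most $10$. The second one belongs to the equation
\begin{equation*}
s^{2}\Box(e^{i\omega\tau}z)=e^{i\omega\tau}\Big((V+\beta\chi)z+\beta\chi\frac{v^{2}}{|v|^{2}}\bar z\Big)\,.
\end{equation*}
Its complexification acts on the pair $(z,\bar z)$. It has diagonal blocks $\bL_{V+\beta\chi}\mp i\omega$ and off-diagonal blocks of size $O(\beta)$. For $\beta=0$ the spectrum in $\{\Re\lambda\geq0\}$ consists of the simple eigenvalues $\pm2i\omega$ and the double eigenvalue $0$. The spectral projections $\mathbf{P}$ for $\beta=0$ are block diagonal. So the off-diagonal blocks do not contribute to $\tr(\mathbf{P}\,\pd_{\beta}\bL)$, the derivative of the sum of each group of eigenvalues. Hence the two simple eigenvalues acquire the real part $\beta\Re\lambda'(0)+O(\beta^{2})$, and the two eigenvalues near $0$ have the sum $2\beta\Re\lambda'(0)+O(\beta^{2})$. For small $\beta>0$ the second block therefore has index at most $1$. Fix such a $\beta$. By upper semicontinuity, $u_{0}$ has index at most $11$ for small $\varepsilon$. The symmetry modes give equality.

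Finally, define real one-forms near $\mathcal{Q}$ by
\begin{equation*}
\mathrm{d}\log(w/v)=e_{4}+i\omega e_{0}\,,\qquad e_{j}=\mathrm{d}p_{j}-p_{j}e_{0}\quad(j=1,2,3)\,.
\end{equation*}
They form an invariant coframe, and $u_{0}^{*}e_{0}=\mathrm{d}t/s$, $u_{0}^{*}e_{j}=\mathrm{d}x_{j}/s$, $u_{0}^{*}e_{4}=0$. So the metrics
\begin{equation*}
a=3e_{0}^{2}+e_{1}^{2}+\ldots+e_{4}^{2}\,,\qquad m=2e_{0}^{2}+e_{1}^{2}+\ldots+e_{4}^{2}
\end{equation*}
satisfy \eqref{Traces}.
\end{proof}

We identify $(\RR^{3}\times\CC)\cup\{\infty\}$ with $S^{5}$ by stereographic projection, so that $e^{\tau J}$ acts by rotations. With an invariant cutoff, we extend $h,a,m$ from a smaller neighbourhood of $\mathcal{Q}$ to invariant metrics on $S^{5}$.

\section{The negatively curved target}
\label{SecTarget}
\subsection{A convex hypersurface with prescribed geometry}
\begin{lemma}
\label{Metric}
There are a constant $K>0$ and a symmetric tensor $c$ on $S^{5}$ such that for every $M>0$ there is a complete metric $g_{M}$ on $\RR^{6}$ with the following properties. It is invariant under $e^{\tau J}$ and has negative sectional curvature. Outside a ball it is isometric to the exterior of a ball in a rescaled hyperbolic space. In terms of the signed distance $y$ from the unit sphere,
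\begin{equation}
\label{Jet}
g_{M}=\mathrm{d}y^{2}+h_{y}\,,\qquad h_{y}=h+Ky\,a+y^{2}(c+M^{2}m)+O(y^{3})\,.
\end{equation}
\end{lemma}
\begin{proof}
Consider any metric $\mathrm{d}y^{2}+h_{y}$ and let $\mathsf{A}=\frac12\pd_{y}h_{y}$. Every two-plane is spanned by vectors $X$ and $\cos\varphi\,\pd_{y}+\sin\varphi\,Y$, where $X,Y$ are orthonormal and tangent to a level set. By the Riccati, Gauss and Codazzi equations, its sectional curvature is
\begin{equation}
\label{Curvature}
\begin{aligned}
&\cos^{2}\varphi\,\big(|\mathsf{A}X|^{2}-(\pd_{y}\mathsf{A})(X,X)\big)+2\sin\varphi\cos\varphi\;\mathsf{C}(X,Y)\\
&\qquad+\sin^{2}\varphi\,\big(\sec_{h_{y}}(X,Y)-\mathsf{A}(X,X)\mathsf{A}(Y,Y)+\mathsf{A}(X,Y)^{2}\big)\,,
\end{aligned}
\end{equation}
where $\mathsf{C}$ is linear in the tangential covariant derivative of $\mathsf{A}$.

Choose a smooth family $H_{r}$, $r>0$, of invariant metrics on $S^{5}$ such that $\pd_{r}H_{r}$ is positive definite, $H_{1}=h$, $\pd_{r}H_{r}|_{r=1}=a$, and $H_{r}$ is $r^{2}$ times the round metric outside a compact interval $I=[r_{0},r_{1}]$. To obtain it, take $h+(r-1)a$ near $r=1$, interpolate linearly to a very small and to a very large round metric, and smooth the corners in $r$. Put
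\begin{equation*}
g_{0}=\rho(r)^{-2}\dd r^{2}+H_{r}\,,\qquad \rho(r)=C_{2}e^{C_{1}r}\quad\text{on } I\,.
\end{equation*}
On $I$ we have $\mathsf{A}=\frac12\rho\,\pd_{r}H$ and $\pd_{y}\mathsf{A}=\frac12\rho^{2}(C_{1}\pd_{r}H+\pd_{r}^{2}H)$. If $C_{1}$ is large, the coefficient of $\cos^{2}\varphi$ in \eqref{Curvature} is at most $-\rho^{2}$. The coefficient of $\sin^{2}\varphi$ is at most $C-\rho^{2}/C$, and $\mathsf{C}=O(\rho)$. So the curvature is negative on $I$ if $C_{2}>1$ is large. Outside $I$, the metric is rotationally symmetric with curvatures $-\rho\rho'/r$ and $(1-\rho^{2})/r^{2}$. We extend $\rho$ so that $\rho'>0$ for $r>0$, $\rho=\sqrt{1+r^{2}}$ near $0$, and $\rho=\sqrt{1+C_{3}r^{2}}$ for large $r$, with a large constant $C_{3}$. Then $g_{0}$ is a smooth, complete, negatively curved metric on $\RR^{6}$ which is hyperbolic at infinity up to scaling. It satisfies \eqref{Jet} with $M=0$ and $K=\rho(1)$, and this defines $c$.

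For each $\varepsilon>0$ there is a smooth function $q$, supported in an arbitrarily small neighbourhood of $0$, with $q=y^{2}$ near $0$, $|q|+|q'|\leq\varepsilon$ and $q''\geq-\varepsilon$. One can take $y^{2}$ times a cutoff which varies slowly in $\log|y|$. Let $g_{M}=g_{0}+M^{2}q(y)\,m$. The only term of \eqref{Curvature} that changes by more than $O(M^{2}\varepsilon)$ is the one with $\pd_{y}\mathsf{A}$. Its additional change is $-\frac12M^{2}q''\,m(X,X)\cos^{2}\varphi\leq CM^{2}\varepsilon$. So $g_{M}$ is negatively curved if $\varepsilon$ is small, depending on $M$.
\end{proof}

\subsection{The limit of large mass}
Write points near the unit sphere as $(u,y)$ with $u\in S^{5}$. The wave maps equation for $g_{M}$ is
\begin{equation}
\label{Split}
\Box y=\tfrac12(\pd_{y}h_{y})[u]\,,\qquad
\Box u+\Gamma_{h_{y}}(\pd^{\mu}u,\pd_{\mu}u)+\pd^{\mu}y\;h_{y}^{-1}(\pd_{y}h_{y})\,\pd_{\mu}u=0\,.
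\end{equation}
Since $a[u_{0}]=0$, the map $u_{*}=(u_{0},0)$ is a solution. It is the immersed spiral \eqref{Profile}.

\begin{lemma}
\label{Heavy}
If $M$ is large, the spiral $u_{*}$ into $g_{M}$ has index at most $11$.
\end{lemma}
\begin{proof}
Let $\bL_{h}$ and $\bS_{h}$ belong to the spiral $u_{0}$ into $h$. Split $\bff=(\bX,\boldsymbol{\nu})$ into the variations of $u$ and of $y$, and put $\mathcal{D}=\pd_{\tau}+\xi\cdot\nabla$. By \eqref{Jet} and \eqref{Traces}, the linearization of \eqref{Split} is
\begin{equation}
\label{Coupled}
\begin{aligned}
\pd_{\tau}\bX&=\bL_{h}\bX+\big(0,\ c^{0}\nu_{2}+c^{j}\pd_{j}\nu_{1}+c^{4}\nu_{1}\big)\,,\\
\mathcal{D}\nu_{1}&=\nu_{2}\,,\qquad\mathcal{D}\nu_{2}=\Delta\nu_{1}-\nu_{2}-M^{2}\nu_{1}+F\,.
\end{aligned}
\end{equation}
Here $1\leq j\leq3$, and $F$ is a linear combination of $X_{1},\nabla X_{1},X_{2},\nu_{1}$. Its coefficients and $c^{0},\ldots,c^{4}$ are smooth functions of $\xi$ that do not depend on $M$. So Lemma \ref{Energy} applies, and we fix one $k\geq4$ for all $M\geq1$. We compare $\bS_{M}(T)$ with $\bS_{h}(T)\oplus0$ in the norm $\|\,.\,\|_{k,M}$. Below, $C$ is independent of $T$ and $M$, and $C_{T}$ is independent of $M$.

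\emph{Step 1: smooth data.} Let $\bff$ be real with $\|\bff\|_{k+2,M}\leq1$. By \eqref{Growth}, the solution is bounded by $C_{T}$ in this norm on $[0,T]$. In particular $\|\nu_{1}\|_{H^{k+1}}\leq C_{T}/M$. The function $\tilde\bX=\bX-(0,c^{0}\nu_{1})$ satisfies
\begin{equation*}
\|\pd_{\tau}\tilde\bX-\bL_{h}\tilde\bX\|_{k}\leq C\|\nu_{1}\|_{H^{k}}\leq C_{T}/M\,,
\end{equation*}
because the term $c^{0}\nu_{2}$ cancels. By Duhamel's formula, $\|\bX(T)-\bS_{h}(T)\bX(0)\|_{k}\leq C_{T}/M$. Next put
\begin{equation*}
z=\nu_{2}+\big(\tfrac12+iM\big)\nu_{1}+\frac{F}{iM-\frac12}\,.
\end{equation*}
From \eqref{Coupled} we get
\begin{equation*}
\mathcal{D}z=\big(iM-\tfrac12\big)z+\tfrac14\nu_{1}+\Delta\nu_{1}+\frac{\mathcal{D}F}{iM-\frac12}\,.
\end{equation*}
As $F$ does not contain $\nu_{2}$, the expression $\mathcal{D}F$ contains no factor $M^{2}$ and is bounded by $C_{T}$ in $H^{k-1}$. Integrating along characteristics gives
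\begin{equation*}
z(T,\xi)=e^{(iM-1/2)T}z(0,e^{-T}\xi)+O(C_{T}/M)\quad\text{in }H^{k-1}\,.
\end{equation*}
The dilations $f\mapsto f(e^{-T}\,.\,)$, $T\geq0$, are uniformly bounded on $H^{k-1}(\BB^{3}_{1})$. For derivatives of order at least two this follows by scaling, and for the others by Sobolev embedding. Up to errors $C_{T}/M$, the norm $\|z\|_{H^{k-1}}$ is comparable to $\|\boldsymbol{\nu}\|_{k,M}$. We conclude that for all $\bff\in\cH^{k+2}$
\begin{equation}
\label{Averaging}
\big\|\bS_{M}(T)\bff-(\bS_{h}(T)\bX,0)\big\|_{k,M}\leq Ce^{-T/2}\|\bff\|_{k,M}+C_{T}M^{-1}\|\bff\|_{k+2,M}\,,
\end{equation}
where now $\bX$ denotes the first part of $\bff$. Complex data are handled by splitting into real and imaginary parts.

\emph{Step 2: general data.} Let $\|\bff\|_{k,M}\leq1$. Extending and mollifying each component at scale $\varepsilon$, we write $\bff=\bff'+\bff''$ with
\begin{equation*}
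\|\bff'\|_{k,M}+\|\bff''\|_{k,M}\leq C\,,\qquad\|\bff'\|_{k+2,M}\leq C\varepsilon^{-2}\,,\qquad\|\bff''\|_{1,M}\leq C\varepsilon\,.
\end{equation*}
Apply \eqref{Averaging} to $\bff'$, and apply \eqref{LY} for both semigroups to $\bff''$. This gives
\begin{equation}
\label{NormComparison}
\|\bS_{M}(T)-\bS_{h}(T)\oplus0\|\leq Ce^{-T/2}+C_{T}\varepsilon+C_{T}\varepsilon^{-2}M^{-1}\,.
\end{equation}

\emph{Step 3: counting.} By Lemma \ref{Coupling}, $\bS_{h}(T)$ acts diagonally on an $11$-dimensional invariant subspace, with eigenvalues $1$ and $e^{T}$, and it decays exponentially on an invariant complement. So the resolvent of $\bS_{h}(T)\oplus0$ on the circle of radius $\frac12$ is bounded uniformly in $M$ and in large $T$. Choose $T$ large, then $\varepsilon$ small, then $M$ large. By \eqref{NormComparison}, the circle lies in the resolvent set of every operator on the segment from $\bS_{h}(T)\oplus0$ to $\bS_{M}(T)$. Hence the spectral projection of $\bS_{M}(T)$ for the exterior of the circle has rank $11$. Its range contains all $\cV_{\lambda}$ with $\Re\lambda\geq0$.
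\end{proof}

\section{Proof of the main results}
\label{SecProof}
\begin{proof}[Proof of Theorem \ref{THMblowup}]
\emph{Step 1: the target.} Fix $M$ as in Lemma \ref{Heavy}. Closed hyperbolic six-manifolds exist \cite{Bo}. Their fundamental groups are residually finite, so they have finite covers of arbitrarily large injectivity radius. Rescale such a cover to have the curvature of $g_{M}$ at infinity, remove a large embedded ball, and insert the corresponding ball of $(\RR^{6},g_{M})$. The result $(N,g)$ is closed and negatively curved, and it contains a neighbourhood of the image of $u_{*}$.

Fix $d\geq3$ and $1<R<R'$, and regard $u_{*}$ as a wave map on $\cC_{R'}\subset\RR^{1+d}$. Let $\Sigma=\{s=1,\ |x|\leq R\}$. The Cauchy data of $u_{*}$ on $\Sigma$ take values in the inserted ball. So they extend to smooth data $\mathbf{u}_{*}$ on $\RR^{d}$ that are constant outside a compact set. We work in the coordinates $(p,w,y)$. For a function $\phi$ defined near $\Sigma$, let $[\phi]$ be the $\cH^{k}$-norm of its Cauchy data on $\Sigma$.

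By Lemmas \ref{Heavy} and \ref{Lift}, $u_{*}$ is spectrally stable on $\cC_{R}$. Hence there is $\gamma_{0}>0$ such that every Jacobi field splits as
\begin{equation}
\label{Decomposition}
\phi=Zu_{*}+\phi^{\sharp}\,,\qquad Z\in\mathfrak{a}_{d}\,,\quad|Z|\leq C[\phi]\,,\qquad[\phi^{\sharp}(s\,.\,)]\leq Cs^{\gamma_{0}}[\phi]\quad(0<s\leq1)\,.
\end{equation}

\emph{Step 2: one renormalization.} Let $\sigma\leq\frac14$ be a positive integer power of $e^{-2\pi/\omega}$. We also write $\sigma$ for the dilation by this factor, so that $u_{*}\circ\sigma=u_{*}$. Consider the region
\begin{equation*}
\mathcal{G}=\big\{\sigma/4\leq s\leq1\,,\ |x|\leq\min\{R's,\ R-1+s\}\big\}\,.
\end{equation*}
Its lateral boundary is null or spacelike, and $\sigma\Sigma$ lies in its interior. Put $\eta=\|\tilde g-g\|_{C^{k+1}}$. Suppose that $u$ has smooth data on $\Sigma$ with $\delta=[u-u_{*}]$, and let $\phi$ be the Jacobi field with the same data as $u-u_{*}$. If $\delta$ and $\eta$ are small depending on $\sigma$, the standard local theory gives a smooth wave map $u$ into $(N,\tilde g)$ on $\mathcal{G}$ with
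\begin{equation}
\label{Local}
\|u-u_{*}\|_{\mathcal{G}}\leq C_{\sigma}(\delta+\eta)\,,\qquad\|u-u_{*}-\phi\|_{\mathcal{G}}\leq C_{\sigma}(\delta^{2}+\eta)\,.
\end{equation}
Here $\|\,.\,\|_{\mathcal{G}}$ is the supremum of the $L^{2}$-norms of all spacetime derivatives of order at most $k$, taken over the intersections of $\mathcal{G}$ with hyperplanes of slope at most $\frac12$. The second bound is the energy estimate for the linearized equation with zero data and a source that is $O(\delta^{2}+\eta)$ in $H^{k-1}$.

Let $Z$ be as in \eqref{Decomposition} and put $\Lambda=\exp(-Z)$. The maps $u_{*}$ and $Zu_{*}$ are smooth, so $(u_{*}+Zu_{*})\circ\Lambda=u_{*}+O(C_{\sigma}\delta^{2})$ in $C^{k}$ near $\sigma\Sigma$. With \eqref{Local} we obtain
\begin{equation*}
[u\circ\Lambda\sigma-u_{*}]\leq[\phi^{\sharp}\circ\Lambda\sigma]+C_{\sigma}(\delta^{2}+\eta)\,.
\end{equation*}
Now $\phi^{\sharp}\circ\sigma$ is a Jacobi field along $u_{*}$, and by \eqref{Decomposition} its data on $2\Sigma$ have size $C\sigma^{\gamma_{0}}\delta$. The slice $\sigma^{-1}\Lambda\sigma\Sigma$ is $O(\delta/\sigma)$-close to $\Sigma$. For small $\delta$ it therefore lies in a fixed compact part of $\cC_{R'}$ within the domain of dependence of $2\Sigma$. The energy estimate gives $[\phi^{\sharp}\circ\Lambda\sigma]\leq C\sigma^{\gamma_{0}}\delta$, with $C$ independent of $\sigma$. Fix $\sigma$ with $C\sigma^{\gamma_{0}}\leq\frac14$. Then for all small $\delta$ and $\eta$
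\begin{equation}
\label{Contraction}
[u\circ\Lambda\sigma-u_{*}]\leq\tfrac12\delta+C_{\sigma}\eta\,,\qquad|\Lambda-\operatorname{id}|\leq C\delta\,.
\end{equation}

\emph{Step 3: iteration.} The wave maps equation is invariant under $\mathfrak{A}_{d}$, whatever the target metric is. So for small $\delta_{*}$ we can iterate \eqref{Contraction}. We obtain $\Lambda_{j}\in\mathfrak{A}_{d}$ and smooth wave maps $u^{j}$ on $\mathcal{G}$, $j\geq0$, such that $u^{0}$ has the data $\mathbf{u}$ on $\Sigma$ and $u^{j+1}$ has the data of $u^{j}\circ\Lambda_{j}\sigma$. The numbers $\delta_{j}=[u^{j}-u_{*}]$ satisfy
\begin{equation*}
\delta_{j}\leq2^{-j}\delta_{0}+2C_{\sigma}\eta\,,\qquad|\Lambda_{j}-\operatorname{id}|\leq C\delta_{j}\,.
\end{equation*}
Each map $\Lambda_{j}\sigma$ has Lipschitz constant at most $\frac12$ and moves the origin by $O(\delta_{*})$. So the compositions $A_{j}=\Lambda_{0}\sigma\cdots\Lambda_{j-1}\sigma$ converge to a constant map, whose value we call $z_{*}=(t_{*},x_{*})$. Moreover $z_{j}=A_{j}^{-1}z_{*}=O(\delta_{*})$ uniformly in $j$.

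Since $R>1$, the part of the solid backward cone of $z_{j}$ between $\Sigma$ and $\Lambda_{j}\sigma\Sigma$ lies in $\mathcal{G}$. The images of these parts under $A_{j}$ cover the backward cone of $z_{*}$ from time $-1$ on, except for its tip. By uniqueness, the maps $u^{j}\circ A_{j}^{-1}$ fit together to a smooth wave map $u$ on this cone, with data $\mathbf{u}$.

Finally $\pd_{t}u_{*}(-1,0)\neq0$, so $|\pd u^{j}(-1,0)|$ is bounded below uniformly in $j$. The linear part of $A_{j}$ has norm at most $2^{-j}$. Hence $|\pd u|\gtrsim2^{j}$ at the points $A_{j}(-1,0)$, which lie in the cone and converge to $z_{*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMprofile}]
For $\eta=0$ we have $\delta_{j}\lesssim2^{-j}\delta$. The map $\sigma^{i}\Lambda_{j+i}\sigma^{-i}$ has the same linear part as $\Lambda_{j+i}$ and a smaller translation part. So the products
\begin{equation*}
\Xi_{j}=\Lambda_{j}\,(\sigma\Lambda_{j+1}\sigma^{-1})\,(\sigma^{2}\Lambda_{j+2}\sigma^{-2})\cdots
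\end{equation*}
converge in $\mathfrak{A}_{d}$, with $\Xi_{j}=\operatorname{id}+O(2^{-j}\delta)$ and $\Xi_{j}(0)=z_{j}$. Put $\Lambda=\Xi_{0}$. Then $\Lambda\sigma^{j}=A_{j}\Xi_{j}$, and therefore $u\circ\Lambda\circ\sigma^{j}=u^{j}\circ\Xi_{j}$ on $\cC_{1}\cap\{\sigma/2\leq s\leq\frac12\}$. By \eqref{Local}, Sobolev embedding and the smoothness of $u_{*}$, this map is $O(2^{-j}\delta)$-close to $u_{*}=u_{*}\circ\sigma^{j}$ in $C^{1}$ on that set. Undoing the dilation $\sigma^{j}$ gives the claim, with $\gamma$ defined by $\sigma^{\gamma}=\frac12$.
\end{proof}

\end{document}
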